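# Galois Groups of Sparse Polynomials of Large Degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the non-cyclotomic part of $ax^n+bx^k+c\in\mathbb Z[x]$, with $\gcd(n,k)=1$, has alternating or symmetric Galois group once $n$ exceeds a fixed power of the size of the coefficients. The same holds for polynomials with any fixed number of terms, under two conditions on the exponents that almost all exponent vectors satisfy. We make no assumption about irreducibility or about the primes dividing the coefficients. The main step shows that a factor with small power sums forces Frobenius elements at different primes to commute.

## 1 Introduction

Throughout the paper,
$$f=c_0+c_1x^{n_1}+\dots+c_rx^{n_r},$$
where $r\ge2$, the $c_i$ are nonzero integers, $0<n_1<\dots<n_r=n$ and $\gcd(n_1,\dots,n_r)=1$. Put $H=\max|c_i|$. Let $f_0$ be $f$ with all of its cyclotomic factors removed, and let $m=\deg f_0$. For trinomials our result is the following.

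**Theorem 1.1.** *There is an absolute constant $C$ such that if $r=2$ and $n\ge(2H)^C$, then $f_0$ is irreducible over $\mathbb Q$ and its Galois group is $A_m$ or $S_m$.*

Garmi [Ga] computed the Galois group of $x^n+ax^k+b$ for large $n$ when $|ab|\le3$, and for several further pairs with $|ab|\le5$. Theorem 1.1 covers all coefficients up to a power of $n$.

The discriminant decides between the two groups. If no root of $f=ax^n+bx^k+c$ is a root of unity, then by [Sw] the group is $A_n$ exactly when
$$(-1)^{n(n-1)/2}a^{n-k-1}c^{k-1}\left(n^na^kc^{n-k}-(-1)^nk^k(n-k)^{n-k}b^n\right)$$
is a square. For example, if $4\mid n$ and $|b|>|a|+|c|$, then $f$ has exactly two real roots and the group is $S_n$. We do not prove that $A_m$ never occurs.

Theorem 1.1 is a special case of our main result, which allows any number of terms.

**Theorem 1.2.** *For every $r\ge2$ and $\varepsilon>0$ there is a constant $C$ with the following property. Assume that*

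1. *there is no nontrivial relation $t_1n_1+\dots+t_rn_r=0$ with integers $|t_i|\le n^\varepsilon$,*
2. *$\max(n_1,\,n-n_{r-1})\ge\varepsilon n$, and*
3. *$n\ge(2H)^C$.*

*Then $m>n/2$, the polynomial $f_0$ is irreducible over $\mathbb Q$, and its Galois group is $A_m$ or $S_m$. In particular, $f_0$ is irreducible over every number field of degree less than $m$.*

Some condition like (1) is needed, as $(1+2x^i)(1+3x^j)$ and reciprocal polynomials show. Condition (2) comes from our method. Both are automatic for trinomials. For any $r$ and large $n$, they hold with $\varepsilon=1/(r+1)$ for the exponents $1,t,\dots,t^{r-2},n$, where $t=\lfloor n^{1/r}\rfloor$. They also hold for typical exponents.

**Corollary 1.3.** *Fix $r\ge2$ and nonzero integers $c_0,\dots,c_r$. For all but $o(N^r)$ of the coprime exponent vectors with $n\le N$, the Galois group of $f_0$ is $A_m$ or $S_m$.*

Earlier work on Galois groups of trinomials is based on ramification. Nart and Vila [NV], Osada [Os], and Cohen, Movahhedi and Salinier [CMS] treat families whose inertia groups can be controlled. Garmi allows difficult ramification at the primes dividing $ab$, and then excludes subfields using tables of number fields of small root discriminant. This requires small coefficients, since class field towers give infinitely many fields of bounded root discriminant.

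More is known about irreducibility. Schinzel [Sc, Chapter 6], building on Ljunggren [Lj], developed a factorization theory for sparse polynomials. He also proved that $f_0$ is irreducible for almost all exponents; see [FK]. The explicit degree bounds in this theory, such as those of Sawin, Shusterman and Stoll [SSS], are at least exponential in $\sum c_i^2$. Ljunggren's argument also needs a totally real or CM base field, whereas determining the Galois group requires irreducibility over unknown non-abelian fields. Finally, Theorem 1.2 is a deterministic, sparse counterpart of the results of [BV], [BKK] and [BBK] on random polynomials.

### 1.1 Proof Overview

Let $G$ be the Galois group of $f_0$. The roots have small height, so a Lehmer-type bound forces $G$ to have very large orbits on tuples of roots. This use of heights goes back to Amoroso and David [AD]. In Section 4 we deduce that $G$ contains $A_m$ if it is primitive.

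If $G$ is not primitive, then $f_0$ factors over a field $K$ of degree $(\log n)^{O(1)}$. A factor defines an idempotent modulo $f$. In Section 2 we show that an idempotent with a sparse numerator is trivial. The proof raises it to prime powers, in the spirit of Zalesskii's theorem on group rings [Za]. When $K$ is abelian, Ljunggren's trick supplies the sparse numerator.

The main difficulty is the non-abelian case, treated in Section 3. The power sums $p_j$ of a factor are small on average and satisfy the classical congruences used by Dobrowolski [Do] and Dimitrov [Di]. We show that a suitable matrix with entries $p_{ij}$ then has low rank. Frobenius elements act on its rows and on its columns, and low rank makes the two actions commute. For non-abelian $K$ this is impossible unless almost all the $p_j$ are rational, which again gives a sparse numerator.

### 1.2 Tools and conventions

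We use the classification of finite simple groups in Lemma 4.3. We also use the following consequence of [De, Théorème 1.6], where $h$ is the logarithmic Weil height.

**Theorem 1.4** (Delsinne). *For every $s$ there are $c(s),\kappa(s)>0$ such that any multiplicatively independent algebraic numbers $\gamma_1,\dots,\gamma_s$ satisfy*
$$h(\gamma_1)\cdots h(\gamma_s)\ge c(s)D^{-1}(\log3D)^{-\kappa(s)},\qquad D=[\mathbb Q^{\rm ab}(\gamma_1,\dots,\gamma_s):\mathbb Q^{\rm ab}].$$

Suppose that Theorem 1.2 fails for some $r$ and $\varepsilon$. Then there is a sequence of counterexamples with $n\to\infty$ and $H=n^{o(1)}$. Put $f^*=x^nf(1/x)$. After halving $\varepsilon$ and replacing $f$ by $f^*$ where necessary, we may assume that
$$n_1\ge\varepsilon n.$$
**All statements below concern large $n$ along this sequence**, and we pass to subsequences freely. We write $A\preceq B$ for $A\le n^{o(1)}B$. The house $\|\gamma\|$ is the largest absolute value of a conjugate of $\gamma$. We let $\Omega$ be the set of roots of $f_0$, and $S$ the set of primes dividing $c_0\cdots c_r$.

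Put $\mathbf n=(n_1,\dots,n_r)$ and $F=c_0+c_1x_1+\dots+c_rx_r$, so that $f=F(x^{\mathbf n})$. For each $D\ge1$, the polynomial $F(x_1^D,\dots,x_r^D)$ defines a smooth projective hypersurface of positive dimension, so it is absolutely irreducible. Hence $F$ is prime in the ring $\overline{\mathbb Q}[\mathbb Q^r]$ of polynomials with rational exponents.

Call $\mathbf t\in\mathbb Q^r$ *small* if the numerators and denominators of its entries are $\preceq1$ in absolute value. By hypothesis (1), the map $\mathbf t\mapsto\mathbf t\cdot\mathbf n$ is injective on small vectors.

## 2 Sparse Analysis

### 2.1 The size of the roots

For a set $B$ of roots of $f$, put $p_j(B)=\sum_{\alpha\in B}\alpha^{-j}$. Let $Q=c_0^{\lceil1/\varepsilon\rceil}$.

**Lemma 2.1.**

1. *If $\gamma$ is a product of at most $n$ reciprocals of roots of $f$, then $Q\gamma$ is an algebraic integer and $\|\gamma\|\preceq1$. Every root has height $O(n^{-1}\log n)$.*
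2. *For every set $B$ of roots, $\sum_{j\le n}|p_j(B)|^2\preceq n^2$.*

*Proof.* The reciprocal $\beta$ of a root satisfies $c_0\beta^n+c_1\beta^{n-n_1}+\dots+c_r=0$. So if $|\beta|_v>1$, then $|c_0\beta^{n_1}|_v$ is at most $1$ for finite $v$, and at most $rH$ for infinite $v$. This gives (1).

On a ray from the origin, $\operatorname{Re}f$ has at most $r$ zeros by Descartes' rule. Thus $\arg f$ changes by $O(1)$ along any ray free of roots. By the argument principle, every sector of angle $1/n$ contains $O(1)$ roots.

Put $\rho=(1-1/n)/\max(1,\max|\beta|)$, so that $\rho^n\succeq1$. For $|z|\le1-1/n$ we have $|1-z|\gg1/n+|\arg z|$. Letting $\beta,\beta'$ run over the reciprocals of the elements of $B$, we obtain
$$\sum_{j\ge0}|p_j(B)|^2\rho^{2j}=\sum_{\beta,\beta'}\frac1{1-\rho^2\beta\overline{\beta'}}\ll n\sum_{i\le n}\frac ni\ll n^2\log n.\qquad\square$$

### 2.2 Common roots

**Lemma 2.2.** *Let $P_1,P_2$ be coprime nonzero Laurent polynomials in $r$ variables over any field $k$, with small exponent vectors. Then the greatest common divisor of $P_1(x^{\mathbf n})$ and $P_2(x^{\mathbf n})$ in $k[x^{\pm1}]$ has degree $\preceq n^{1-\varepsilon}$.*

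*Proof.* We may assume that $P_1,P_2$ are coprime polynomials of degree at most $D\preceq1$. Put $T=\lfloor n^\varepsilon\rfloor$. We must bound the dimension of
$$\mathcal R=k[x^{\pm1}]/(P_1(x^{\mathbf n}),P_2(x^{\mathbf n})),$$
which is spanned by the $x^j$ with $0\le j\le Tn$.

Let $\mathcal A$ be the set of integers $\mathbf t\cdot\mathbf n$ with $t_i\in\mathbb Z_{\ge0}$ and $\sum t_i\le T$. By hypothesis (1), $|\mathcal A|\gg T^r$. The homogenizations of $P_1,P_2$ form a regular sequence, so the Hilbert function of their quotient in degree $T$ is at most $D^2\binom{T+r-2}{r-2}$. Hence the $x^j$ with $j$ in any one translate of $\mathcal A$ span a subspace of $\mathcal R$ of dimension $O(D^2T^{r-2})$.

A translate of $\mathcal A$ by a random integer in $[-Tn,Tn]$ contains a given integer of $[0,Tn]$ with probability $\gg T^{r-1}/n$. So $O(nT^{1-r}\log n)$ translates cover these integers, and $\dim\mathcal R\ll D^2nT^{-1}\log n$. $\square$

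**Corollary 2.3.**

1. *$n-m\preceq n^{1-\varepsilon}$.*
2. *Every $\alpha\in\Omega$ is a simple root of $ff^*$.*
3. *An inertia group above a prime $p\notin S$ moves $\preceq n^{1-\varepsilon}$ elements of $\Omega$.*

*Proof.* The polynomial $F$ is coprime to $F(x_1^{-1},\dots,x_r^{-1})$. It is also coprime to $\sum n_ic_ix_i$, both over $\mathbb Q$ and over $\mathbb F_p$ for $p\notin S$. The latter polynomial is nonzero modulo $p$ because the $n_i$ are coprime. So Lemma 2.2 bounds the degrees of $\gcd(f,f^*)$, of $\gcd(f,f')$, and of $\gcd(f\bmod p,f'\bmod p)$.

The cyclotomic part of $f$ divides $f^*$, which gives (1). By Lemma 2.1 and Theorem 1.4, each $\alpha\in\Omega$ has $\succeq n$ conjugates, which gives (2). Inertia fixes every root whose reduction is simple, which gives (3). $\square$

### 2.3 Sparse idempotents

Let $\operatorname{dist}$ be the word metric on $\mathbb Z$ for the generators $\pm n_1,\dots,\pm n_r$. All distances in this subsection refer to it.

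**Lemma 2.4.** *Work over a field in which $c_0\cdots c_r\ne0$. Let $a=fq$ be a Laurent polynomial whose exponents lie in an interval of length $Ln$.*

1. *Every exponent of $q$ is within distance $L/\varepsilon$ of an exponent of $a$.*
2. *If $a=a_1+a_2$, and the exponents of $a_1$ are at distance greater than $2L/\varepsilon+2$ from those of $a_2$, then $f\mid a_1$.*
3. *Suppose $a=A(x^{\mathbf n})$, where each exponent vector $\mathbf t\in\mathbb Q^r$ of $A$ is small and has $\mathbf t\cdot\mathbf n\in\mathbb Z$. Then $F\mid A$. If $A$ has integral exponents, so does the quotient.*

*Proof.* In the power series $1/f$, the exponents up to $Ln$ are sums of at most $Ln/n_1\le L/\varepsilon$ generators. Expanding $q=a/f$ gives (1).

For (2), write $q=q_1+q_2$, with the exponents of $q_i$ within distance $L/\varepsilon$ of those of $a_i$. The two sides of $fq_1-a_1=a_2-fq_2$ have disjoint supports, so both vanish.

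In (3) we can take $L\preceq1$. By (1), $q=A_1(x^{\mathbf n})$, where the exponents of $A_1$ differ from exponents of $A$ by small integral vectors. Then $A-FA_1$ has small exponents and specializes to zero, so it is zero. $\square$

**Proposition 2.5.** *Let $K$ be a number field of degree $\preceq1$. Let $w\in\mathcal O_K[x]$ have $\preceq1$ terms, with coefficients of house $n^{O(1)}$. Let $\vartheta=\Theta(x^{\mathbf n})\in\mathbb Z[x]$, where $\Theta$ is an integral Laurent polynomial whose exponent vectors satisfy $\sum|t_i|\le3$. Assume that $w$ and $\vartheta$ have degree at most $2n$ and that*
$$f\mid w^3-\vartheta^2w.$$
*Then there is a $\kappa\in\{0,1,-1\}$ such that $w=\kappa\vartheta$ at every root of $f$.*

*Proof.* Put $C_0=4/\varepsilon+3$, and join two exponents of $w$ if their distance is at most $C_0$. Each connected component gives a subsum of $w$. We may delete the subsums that are divisible by $f$. Let $w_1$ be one of those remaining, and put $w_2=w-w_1$.

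Up to a power of $x$, we have $w_1=W_1(x^{\mathbf n})$ for a polynomial $W_1$ of degree $\preceq1$ with $F\nmid W_1$. Eliminating $x_r$ by means of $F=0$ and clearing denominators gives a nonzero polynomial with coefficients of house at most $\exp(n^{o(1)})$. So all but $\preceq1$ primes $\ell$ are odd, lie outside $S$, and satisfy $F\nmid W_1$ modulo every prime $\mathfrak l\mid\ell$.

Take such a prime with $\ell\preceq1$. Since $F$ is irreducible modulo $\mathfrak l$, Lemma 2.4(3) gives $f\nmid w_1^\ell$ modulo $\mathfrak l$. On the other hand, $f$ divides
$$w^\ell-\vartheta^{\ell-1}w\equiv w_1^\ell+\left(w_2^\ell-\vartheta^{\ell-1}w\right)\pmod{\mathfrak l}.$$
Modulo $\mathfrak l$, taking an $\ell$-th power multiplies all exponents by $\ell$. So Lemma 2.4(2), with $L=2\ell$, gives an exponent $j$ of $w_1$ for which one of the following holds:

* (a) $\operatorname{dist}(\ell j,\ell j')\le C_0\ell$ for an exponent $j'$ of $w_2$;
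* (b) $\operatorname{dist}(\ell j,j')\le C_0\ell$ for an exponent $j'$ of $w$.

By the pigeonhole principle, two distinct primes $\ell,\ell'\preceq1$ give the same pair $(j,j')$ and the same alternative.

In case (a), write $\ell(j-j')=\mathbf t\cdot\mathbf n$ and $\ell'(j-j')=\mathbf t'\cdot\mathbf n$ using shortest words. Injectivity on small vectors gives $\ell'\mathbf t=\ell\mathbf t'$. Hence $\mathbf t/\ell$ is integral and $\operatorname{dist}(j,j')\le C_0$, although $j$ and $j'$ lie in different components.

So (b) holds, and $\operatorname{dist}((\ell-\ell')j,0)\preceq1$. Thus $j$, and with it every exponent of $w_1$, equals $\mathbf t\cdot\mathbf n$ for some small rational vector $\mathbf t$.

This applies to every remaining component, so $w=W(x^{\mathbf n})$ where $W$ has small rational exponents. By Lemma 2.4(3), the prime $F$ divides $W(W-\Theta)(W+\Theta)$, and hence divides one of the three factors. For a root $\alpha$, now substitute $x_i^t=\exp(tn_i\log\alpha)$. $\square$

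**Corollary 2.6.** *The polynomial $f_0$ is irreducible over every abelian number field $K$ of degree $\preceq1$, including $\mathbb Q$.*

*Proof.* Otherwise $c_rf=g_1g_2$ in $K[x]$, where each $g_i$ has leading coefficient $c_r$ and has a root in $\Omega$. By Gauss's lemma, $g_i\in\mathcal O_K[x]$. Following Ljunggren, put
$$\tilde g_i=x^{\deg g_i}\,\overline{g_i}(1/x),\qquad u=g_1\tilde g_2,\qquad v=\tilde g_1g_2.$$
Complex conjugation commutes with every $\sigma\in\operatorname{Gal}(K/\mathbb Q)$, so $|\sigma u|=|c_rf|$ on the unit circle. By Parseval's identity, the coefficients $u_j$ of $u$ satisfy
$$\sum_j|\sigma u_j|^2=c_r^2\sum_ic_i^2\preceq1.$$
After averaging over $\sigma$, each nonzero $u_j$ contributes at least $1$. So $u$ has $\preceq1$ terms, each with a coefficient of house $\preceq1$. The same holds for $v$.

Put $w=xu'v$ and $\vartheta=c_r^2xf'f^*$. Differentiating $uv=c_r^2ff^*$ gives $\vartheta-w\equiv xuv'\pmod f$, so $f\mid w(\vartheta-w)$. We have $w=\vartheta$ at the roots of $g_1$ and $w=0$ at the roots of $g_2$. Since $\vartheta$ has no zero in $\Omega$, this contradicts Proposition 2.5. $\square$

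## 3 Frobenius Analysis

The goal of this section is Proposition 3.3. Nothing else from it is needed later.

### 3.1 Primes that do not split

Here "split" always means "split completely".

**Lemma 3.1.** *Let $M$ be a number field unramified outside $S$, of degree $e$ with $2\le e\le(\log n)^{O(1)}$. Fix $\eta>0$.*

1. *At least $n^{c}$ primes up to $n^\eta$ do not split in $M$, for some $c=c(\eta)>0$.*
2. *If $e\ge3$ and $1\le Y\le n^2$, there is an $L\in[Y,Yn^\eta]$ such that $\succeq L$ primes in $(L/2,L]$ do not split in $M$.*

*Proof.* The standard bound for the different [Se, III §6] gives
$$\frac1e\log|D_M|\le\sum_{p\in S}\log p+|S|\log e=o(\log n).$$
For the last step we used $\prod_{p\in S}p=n^{o(1)}$, which implies $|S|=o(\log n/\log\log n)$. The Hadamard factorization of $\zeta_M$ gives, for $1<\operatorname{Re}s\le2$,
$$-\operatorname{Re}\frac{\zeta_M'}{\zeta_M}(s)\le\operatorname{Re}\frac1{s-1}+\frac12\log|D_M|+O\big(e\log(2+|s|)\big).$$

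Let $\Phi(y)=\int\hat\Phi(t)\exp(-ity)\,dt$ be smooth, even and compactly supported, with $\Phi\ge0$ and $\hat\Phi\ge0$. Put $s=1+\xi+it/\log n$, integrate the inequality against $\hat\Phi(t)$, and let $\xi\to0^+$. Keeping only the split primes on the left, we obtain
$$\sum_{p\text{ split}}\frac{\log p}p\,\Phi\left(\frac{\log p}{\log n}\right)\le\left(\frac1e\int_0^\infty\Phi+o(1)\right)\log n.\tag{3.1}$$

Fix such a function $\Psi$, supported in $[-\eta/2,\eta/2]$ and with integral $1$. Take $\Phi=\Psi$ and compare (3.1) with Mertens' theorem. This shows that $\sum(\log p)/p\gg\log n$ over the non-split primes up to $n^\eta$. Any $T$ primes contribute $O(\log 2T)$ to such a sum, which proves (1).

For (2), put $a=\log Y/\log n+\eta/2$ and
$$\Phi(y)=2\Psi(y)+\Psi(y-a)+\Psi(y+a).$$
Then $0\le\hat\Phi\le4\hat\Psi$ and $\int_0^\infty\Phi=2$. Give $p$ the weight $\frac{\log p}p\Psi\big(\frac{\log p}{\log n}-a\big)$. The total weight is $(1+o(1))\log n$, and by (3.1) the split primes have weight at most $(2/3+o(1))\log n$. Hence the non-split primes have weight $\gg1$ in one of the $O(\log n)$ dyadic intervals covering $[Y,Yn^\eta]$. $\square$

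### 3.2 Admissible sequences

In this subsection $K$ is a number field of degree $d\le(\log n)^{O(1)}$ that is unramified outside $S$, is **not Galois** over $\mathbb Q$, and has no subfields other than $\mathbb Q$ and $K$. In particular $d\ge3$. The next definition records the congruences satisfied by power sums.

**Definition 3.2.** A sequence $(b_j)_{1\le j<N}$ of elements of $\mathcal O_K$ with trace zero is *admissible* if it has the following two properties.

* (A1) There is a positive integer $P\le n^2/N$ such that $b_{pj}\equiv b_j^p\pmod p$ whenever $p\nmid P$ is prime and $pj<N$.
* (A2) Let $\tilde b_k=\sum_{u\le U}t_ub_{uk}$ with $t_u\in\mathbb Z$, and let $Uj<N$. If $\tilde b_k=0$ for all proper divisors $k$ of $j$, then $j\mid\tilde b_j$.

**Proposition 3.3.** *Fix $\delta>0$. If a nonzero admissible sequence has its first nonzero term at $j_0$, then*
$$j_0\sum_{j<N}\|b_j\|^2>N^3n^{-\delta}.$$

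*Proof.* For the given $n$, take a counterexample with $N$ minimal. Put
$$E=\sum_{j<N}\|b_j\|^2,\qquad X=N/j_0,\qquad\eta=\delta/30.$$
Then $E\le j_0^2X^3n^{-30\eta}$. By (A2), $j_0\mid b_{j_0}$. Hence $j_0^2\le E$, and so $X\ge n^{10\eta}$.

Apply Lemma 3.1(2) to $K$ with $Y=Xn^{-2\eta}$, obtaining $L$. Each $j<N$ has $O(1)$ prime factors greater than $L/2$. By averaging, there is a set $\mathcal L$ of $\succeq L$ non-split primes $\ell\in(L/2,L]$, none dividing $P$, such that
$$\sum_{j<N/\ell}\|b_{\ell j}/\ell\|^2\preceq E/L^3\le j_0^2n^{-24\eta}.\tag{3.2}$$
Put $U=\lfloor n^\eta/2\rfloor$, so that $\ell j_0U<N$ for all $\ell\in\mathcal L$.

*Step 1: $b_{\ell j}=0$ for all $\ell\in\mathcal L$ and $j<j_0$.*

Put $b'_j=b_{\ell j}/\ell$ for $j<j_0$. These numbers are integral by (A1), because $b_j=0$. They have trace zero, and they satisfy (A1) with $P\ell\le n^2/j_0$ in place of $P$.

They also satisfy (A2). Indeed, let $\tilde b'$ be a combination as in (A2) that is defined at $j$ and vanishes at the proper divisors of $j$. The corresponding combination $\tilde b$ vanishes at every divisor of $j$, since only indices below $j_0$ occur there. It also vanishes at $\ell k$ for every proper divisor $k$ of $j$. This covers all proper divisors of $\ell j$, so $\ell j\mid\tilde b_{\ell j}$, that is, $j\mid\tilde b'_j$.

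Thus $b'$ is admissible. Suppose it is nonzero, and define $j_0'$ and $E'$ as for $b$. By (3.2),
$$j_0'E'\le(E')^{3/2}\preceq j_0^3n^{-36\eta}.$$
Then $b'$ is a shorter counterexample, contrary to minimality.

*Step 2: a matrix of low rank.*

Put $a_j=b_{j_0j}$. We claim that there is an $R\preceq1$ such that any $R$ of the vectors
$$\big(a_u;\,(a_{\ell u})_{\ell\in\mathcal L}\big),\qquad u\le U,$$
are linearly dependent over $\mathbb Q$.

The integer $j_0$ has $\preceq1$ divisors, and $K$ has $n^{O(d)}$ integers of house $n^{O(1)}$. So the subset sums of the vectors $(b_{uk})_{k\mid j_0}$ take fewer than $2^R$ values, for some $R\preceq1$. Given any $R$ indices $u$, we can therefore find $t_u\in\{0,\pm1\}$, supported on those indices and not all zero, with $\tilde b_k=0$ for all $k\mid j_0$.

We show that $\tilde b_{\ell k}=0$ as well, for all $k\mid j_0$ and $\ell\in\mathcal L$. Otherwise, fix $\ell$ and take the least $k$ for which this fails. Then $\tilde b$ vanishes at all proper divisors of $\ell k$, so $\ell k\mid\tilde b_{\ell k}$. By (3.2),
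$$k\le\|\tilde b_{\ell k}/\ell\|\preceq j_0n^{-12\eta}.$$
Hence $Uk<j_0$, and Step 1 gives $\tilde b_{\ell k}=0$, a contradiction. The case $k=j_0$ is the claim.

*Step 3: Frobenius elements commute.*

Let $\Gamma$ be the Galois group of the normal closure of $K$. For embeddings $\phi,\psi$ of $K$ into this closure, put
$$v_u(\phi,\psi)=\big(\psi(a_u);\,(\phi(a_{\ell u}))_{\ell\in\mathcal L}\big).$$
By Step 2, the $\overline{\mathbb Q}$-span $V(\phi,\psi)$ of these vectors, for $u\le U$, has a basis $\{v_{u_i}(\phi,\psi)\}$ with fewer than $R$ elements. To each quadruple of embeddings $(\phi,\psi,\phi',\psi')$ we attach a nonzero algebraic integer $\Delta$, as follows.

* If $v_1(\phi',\psi')\notin V(\phi,\psi)$, let $\Delta$ be a nonzero maximal minor of the matrix formed by the basis and $v_1(\phi',\psi')$.
* Otherwise, let $\Delta$ be a nonzero maximal minor of the basis alone.

In the second case, Cramer's rule gives algebraic integers $\Delta_i$ with
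$$\Delta\,v_1(\phi',\psi')=\sum_i\Delta_i\,v_{u_i}(\phi,\psi).\tag{3.3}$$

Each $\Delta$ has degree at most $d^4$ and satisfies $\log\|\Delta\|\preceq1$. The element $a_1$ is nonzero and has trace zero, so it generates $K$. Call a prime *exceptional* if it divides $P$, the discriminant of $a_1$, or the norm of one of the $d^4$ numbers $\Delta$. There are $\preceq1$ exceptional primes.

Let $\ell\in\mathcal L$ and $q\le U$ be non-exceptional primes. Choose any primes $\mathfrak l,\mathfrak q$ of the normal closure above them, with Frobenius elements $\sigma,\tau\in\Gamma$. Fix $\phi$, and consider the quadruple
$$(\phi,\psi,\phi',\psi')=(\phi,\ \sigma\phi,\ \tau\phi,\ \tau\sigma\phi).$$
By (A1),
$$v_1(\phi',\psi')\equiv v_q(\phi,\psi)\pmod{\mathfrak q}.$$
Since $v_q(\phi,\psi)\in V(\phi,\psi)$, the first case above would give $\mathfrak q\mid\Delta$. So (3.3) holds. Its first coordinate and its coordinate at $\ell$ are
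$$\Delta\,\tau\sigma\phi(a_1)=\sum_i\Delta_i\,\sigma\phi(a_{u_i}),\qquad\Delta\,\tau\phi(a_\ell)=\sum_i\Delta_i\,\phi(a_{\ell u_i}).$$
By (A1) again, the second equation reduces to
$$\Delta\,\sigma\tau\phi(a_1)\equiv\sum_i\Delta_i\,\sigma\phi(a_{u_i})\pmod{\mathfrak l}.$$
Comparing with the first, we see that $\mathfrak l$ divides $\Delta\,\big(\sigma\tau\phi(a_1)-\tau\sigma\phi(a_1)\big)$. As $\ell$ is not exceptional, $\sigma\tau\phi=\tau\sigma\phi$. This holds for every $\phi$, so $\sigma\tau=\tau\sigma$.

*Step 4: too many primes split.*

Fix a non-exceptional $\ell\in\mathcal L$. It does not split, so its Frobenius class generates a nontrivial normal subgroup of $\Gamma$. Since $\Gamma$ acts primitively on the embeddings of $K$, this subgroup is transitive. Its centralizer $Z$ is therefore normal and semiregular. By Step 3, $Z$ contains every Frobenius element above every non-exceptional $q\le U$.

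If $Z=1$, put $M=K$. Otherwise $Z$ is regular, so $\Gamma/Z$ is isomorphic to a point stabilizer. This stabilizer is nontrivial because $K$ is not Galois, so it has a subgroup of index between $2$ and $d-1$. Let $M$ be the fixed field of the preimage of that subgroup in $\Gamma$.

In both cases, all but $\preceq1$ of the primes $q\le U$ split in $M$. This contradicts Lemma 3.1(1). $\square$

## 4 Global Implications of Small Height

**Lemma 4.1.** *Let $a,b$ be coprime nonzero integers with $|a|,|b|\preceq1$, and let $\gamma\in\overline{\mathbb Q}^\times$. The curve $y^az^b=\gamma$ contains $\preceq n^{1-\varepsilon}$ pairs of distinct roots of $f$.*

*Proof.* Parametrize the curve by $(y,z)=(\lambda x^b,\mu x^{-a})$. The Laurent polynomials
$$c_0+\sum_ic_i\lambda^{n_i}x_i^b\qquad\text{and}\qquad c_0+\sum_ic_i\mu^{n_i}x_i^{-a}$$
are irreducible. If they are coprime, Lemma 2.2 applies. Otherwise their Newton simplices are translates of each other, which forces $b=-a$ because $r\ge2$. Comparing coefficients gives $\lambda^{n_i}=\mu^{n_i}$ for all $i$, so $\lambda=\mu$. The curve is then $y=z$, which contains no pair of distinct roots. $\square$

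**Proposition 4.2.** *Fix $s$. Any $s$ distinct elements of $\Omega$ are multiplicatively independent. Consequently, every orbit of $G$ on $s$-tuples of distinct elements of $\Omega$ has size at least $n^s/(\log n)^{O(1)}$.*

*Proof.* By Lemma 2.1 and Theorem 1.4, any $s$ independent roots generate a field of degree at least $n^s/(\log n)^{O(1)}$ over $\mathbb Q^{\rm ab}$. So it suffices to prove the first assertion, which is clear for $s=1$.

No two distinct elements of $\Omega$ have a root of unity $\zeta$ as their ratio. Otherwise the conjugates of the pair over $\mathbb Q^{\rm ab}$ would give $\succeq n$ points on $y/z=\zeta$, contrary to Lemma 4.1.

Now let $s\ge2$ and assume the assertion for $s-1$. Suppose that $\alpha_1^{e_1}\cdots\alpha_s^{e_s}$ is a root of unity, with $\gcd(e_1,\dots,e_s)=1$. Then every $e_i$ is nonzero. By the previous paragraph, $\alpha_s$ lies in $M=\mathbb Q^{\rm ab}(\alpha_1,\dots,\alpha_{s-1})$, which has degree at most $n^{s-1}$ over $\mathbb Q^{\rm ab}$.

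Modulo torsion, the $\alpha_i$ generate a lattice of rank $s-1$, in which $\alpha_1,\dots,\alpha_{s-1}$ generate a sublattice of index $|e_s|$. Minkowski's second theorem gives independent $\gamma_1,\dots,\gamma_{s-1}\in M^\times$ with
$$\prod_ih(\gamma_i)\preceq n^{1-s}/|e_s|.$$
Theorem 1.4 now gives $|e_s|\preceq1$. By symmetry, the same bound holds for every $e_i$.

Put $(a,b)=(e_1,e_2)/\gcd(e_1,e_2)$ and $\gamma=\alpha_1^a\alpha_2^b$. The field $M'=\mathbb Q^{\rm ab}(\gamma,\alpha_3,\dots,\alpha_s)$ has degree $\preceq n^{s-2}$ over $\mathbb Q^{\rm ab}$. By induction, $M'(\alpha_1)$ has degree $\succeq n^{s-1}$. So $(\alpha_1,\alpha_2)$ has $\succeq n$ conjugates over $M'$. They all lie on $y^az^b=\gamma$, contrary to Lemma 4.1. $\square$

**Lemma 4.3.** *If $G$ is primitive on $\Omega$, then it contains $A_m$.*

*Proof.* We use that all orbits on $s$-tuples of distinct points have size $\succeq m^s$, for each fixed $s$. The socle of $G$ is transitive.

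Suppose first that the socle is abelian. Choose $t,t'$ in it and $\alpha\in\Omega$ so that $\alpha,t\alpha,t'\alpha,tt'\alpha$ are distinct. In every quadruple of this form, the first three points determine the fourth. This gives an orbit of size at most $m^3$, which is impossible.

If the socle has $k\ge2$ non-abelian simple factors, make the same choice with $t,t'$ in different factors. This is possible because every orbit of a factor has at least five points. The first three points and the two factors determine the fourth point. By the O'Nan–Scott theorem [DM, Chapter 4], $k=O(\log m)$. We get an orbit of size at most $k^2m^3$, which is again impossible.

So the socle is a non-abelian simple group $T$, and it is alternating or of Lie type. We use the following observation:

> If $t$ is fixed, and $Y\le G$ has order $\preceq1$ and at most $m^t$ conjugates, then every orbit of $Y$ has at most $t+1$ points.

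Indeed, an $s$-tuple inside a $Y$-orbit has a $G$-orbit of size at most $m^{t+1}|Y|^s$.

Suppose $T=A_k$ with $k\ne m$. Then $m\ge\binom k2$ by [DM, Theorem 5.2A]. The natural subgroup $Y=A_5$ has $\binom k5\le m^3$ conjugates and has an orbit with at least five points. This contradicts the observation.

Suppose finally that $T$ is of Lie type, of rank $k$ over $\mathbb F_q$. The known minimal degrees [KL, §§5.2–5.3] give $\log m\gg k\log q$, while $\log|G|\ll k^2\log q$. Since $|G|\succeq m^s$ for every $s$, we have $k\to\infty$, and $T$ is classical.

Fix a large integer $R$. A Levi subgroup of $T$ contains a central quotient $Y$ of $\mathrm{SL}_R(q)$ that acts trivially on a subspace of codimension at most $2R$ of the natural module. We have $|Y|\le q^{R^2}\preceq1$. The group $Y$ is generated by two elements, and there are $q^{O(Rk)}$ matrices $g$ with $\operatorname{rank}(g-1)\le2R$. Automorphisms of $T$ preserve the set of elements represented by such matrices. So $Y$ has $m^{O(R)}$ conjugates, with an absolute implied constant. However, a nontrivial orbit of $Y$ has at least $2^{R-1}$ points [KL, §5.2]. For large $R$ this contradicts the observation. $\square$

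## 5 Proof of Theorem 1.2

*Proof of Theorem 1.2.* By Corollaries 2.3 and 2.6, $m>n/2$ and $G$ is transitive on $\Omega$. By Lemma 4.3, it remains to show that $G$ is primitive.

Suppose not. Let $B$ be a maximal block with $1<|B|<m$, and let $K$ be the fixed field of its stabilizer. The orbit of a pair of distinct points of $B$ has size at most $m|B|$. So Proposition 4.2 gives
$$|B|\ge n/(\log n)^{O(1)},\qquad d=[K:\mathbb Q]=m/|B|\le(\log n)^{O(1)}.$$
By Corollary 2.3(3), an inertia group above $p\notin S$ moves fewer than $|B|$ roots, so it preserves every block. Thus $K$ is unramified outside $S$.

By maximality of $B$, the only subfields of $K$ are $\mathbb Q$ and $K$. If $K$ were Galois, it would be cyclic of prime degree. As $f_0$ factors over $K$, this would contradict Corollary 2.6. So $K$ satisfies the assumptions of Section 3.2.

Put
$$b_j=Q\big(d\,p_j(B)-p_j(\Omega)\big),\qquad1\le j\le n.$$
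By Lemma 2.1, these are integers of $K$ with $\sum\|b_j\|^2\preceq n^2$, and they have trace zero. The reciprocals of the roots are integral away from $c_0$, so (A1) holds with $P=|c_0|$ and $N=n+1$.

To check (A2), write $\tilde b_j=Q\sum_\gamma e_\gamma\gamma^j$. Here the $e_\gamma$ are integers, and each $\gamma$ is $\alpha^{-u}$ for some $\alpha\in\Omega$ and $u\le U$. Define $z_k$ by
$$\prod_\gamma(1-\gamma x)^{e_\gamma}=\prod_{k\ge1}(1-z_kx^k).$$
Each $z_k$ is a homogeneous polynomial of degree $k$ in the $\gamma$, with integer coefficients. Taking logarithmic derivatives gives
$$\tilde b_j=Q\sum_{k\mid j}kz_k^{j/k}.$$
If $\tilde b_k=0$ for all proper divisors $k$ of $j$, then $z_k=0$ for those $k$, and $\tilde b_j=j\,Qz_j$. When $Uj\le n$, the number $Qz_j$ is integral by Lemma 2.1(1). So $(b_j)$ is admissible.

Since $\delta$ in Proposition 3.3 is arbitrary, every $j$ with $b_j\ne0$ satisfies $j\succeq n$. If $j$ is minimal under divisibility among these indices, then (A2) gives $\|b_j\|\ge j\succeq n$. Hence there are $\preceq1$ minimal indices, and each has $\preceq1$ multiples up to $n$. So $b_j=0$ for all but $\preceq1$ values of $j$.

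Let $B'$ be another block. Whenever $b_j=0$, we have $p_j(B)=p_j(B')$. Put
$$w=f\cdot\left(\sum_{\alpha\in B}\frac x{x-\alpha}-\sum_{\alpha\in B'}\frac x{x-\alpha}\right)=-f\cdot\sum_{j\ge1}\big(p_j(B)-p_j(B')\big)x^j.$$
The first expression shows that $w$ is a polynomial of degree at most $n$, with integral coefficients in a field of degree at most $d^2$. The second shows that it has $\preceq1$ terms, with coefficients of house $\preceq n$.

Put $\vartheta=xf'$. Then $w=\vartheta$ on $B$, $w=-\vartheta$ on $B'$, and $w$ is divisible by $f/\prod_{\alpha\in B\cup B'}(x-\alpha)$. Hence $f\mid w^3-\vartheta^2w$. Since $\vartheta$ has no zero in $\Omega$, this contradicts Proposition 2.5.

Thus $G$ is primitive and contains $A_m$. The last assertion of the theorem follows because every subgroup of $G$ of index less than $m$ contains $A_m$. So the assumed sequence of counterexamples does not exist. $\square$

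*Proof of Theorem 1.1.* Apply Theorem 1.2 with $\varepsilon=1/2$. A relation $t_1n_1+t_2n=0$ requires $n\mid t_1$, and $\max(n_1,n-n_1)\ge n/2$. $\square$

*Proof of Corollary 1.3.* Fix $0<\varepsilon<1/r$. At most $\varepsilon N^r$ vectors have $n_1<\varepsilon N$, and $O(N^{r-1+r\varepsilon})$ vectors satisfy a nontrivial relation with coefficients at most $N^\varepsilon$. For large $N$, Theorem 1.2 applies to all the other coprime vectors. Now let $\varepsilon\to0$. $\square$
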